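\documentclass{amsart}
\usepackage{enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\ind}{ind}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

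\title[Baum--Connes with coefficients for affine-free buildings]
{The Baum--Connes conjecture with coefficients for groups acting on affine-free buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a uniformly locally finite building whose Coxeter diagram has no irreducible affine subdiagram of rank at least three. We prove that a locally compact group acting on $X$ satisfies the Baum--Connes conjecture with coefficients if and only if the stabilizers of the spherical residues do. In particular the conjecture holds for the Kac--Moody groups of these types over finite fields. Among them are finitely presented simple Kazhdan groups whose buildings contain flats of arbitrarily large dimension.

The main step is to show that the $K$-theory of any reduced crossed product $A\rtimes_rG$ injects into that of $C(Y,A)\rtimes_rG$, where $Y$ is the combinatorial compactification of Caprace and L\'ecureux \cite{CL11}. Following the strategy of Lafforgue \cite{Laf12}, we deform a resolution of the trivial representation. The deformation takes place in a scale of Hilbert modules, and we show that an index survives an unbounded loss in this scale.
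\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a building of type $(W,S)$, with $S$ finite. Let $G$ be a second countable locally compact group acting continuously on $X$. One would like to understand the operator algebras of $G$ in terms of those of the stabilizers. For discrete $G$ and locally finite $X$, Lescure \cite{Les26} embeds $C^*_r(G)$ in a covariance algebra, which he identifies with the crossed product of a combinatorial compactification of $X$. He proves that this algebra inherits nuclearity and exactness from the stabilizers. Exactness then passes down to $C^*_r(G)$. The subject of this article is the corresponding question in $K$-theory, where nothing passes to subalgebras for free.

Recall that $G$ satisfies the \emph{Baum--Connes conjecture with coefficients} \cite{BCH94} if the assembly map
\[K^{\mathrm{top}}_*(G;A)\longrightarrow K_*(A\rtimes_rG)\]
is bijective for every separable $G$-C$^*$-algebra $A$. Some groups do not \cite{HLS02}. For a group acting on a tree, the conjecture is inherited from the stabilizers, by work of Pimsner \cite{Pim86} and Oyono-Oyono \cite{Oyo01}. Kasparov and Skandalis \cite{KS91,KS03} proved injectivity for proper actions on buildings. Surjectivity is harder, because groups acting on buildings of dimension at least two often have property (T) \cite{DJ02}.

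Following \cite{CM05}, we call $(W,S)$ \emph{affine-free} if its diagram has no irreducible affine subdiagram of rank at least $3$. This class is stable under products. It contains the Gromov hyperbolic Coxeter systems, and all those in which no $m_{s,t}$ equals $3$ or $4$. We call $X$ \emph{uniformly locally finite} if its panels have bounded cardinality. Our main result is the following.

\begin{theorem*}[Theorem~\ref{main}]
Let $G$ act on a uniformly locally finite building of affine-free type. Then $G$ satisfies the Baum--Connes conjecture with coefficients if and only if the stabilizer of every spherical residue does. In particular, the conjecture holds if the action is proper.
\end{theorem*}

No cocompactness is assumed. The theorem therefore applies to every minimal Kac--Moody group of affine-free type over a finite field, and to all its subgroups (Corollary \ref{KM}). It gives the conjecture with coefficients for finitely presented simple Kazhdan groups whose buildings are irreducible and contain flats of arbitrarily large dimension (Example \ref{example}). We deduce it from the following statement, in which $Y$ is the compactification of the set of spherical residues defined in \cite{CL11}.

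\begin{theorem*}[Theorem~\ref{inj}]
Let $G$ act on a uniformly locally finite building of affine-free type. For every separable $G$-C$^*$-algebra $A$, the map $K_*(A\rtimes_rG)\to K_*(C(Y,A)\rtimes_rG)$ is injective.
\end{theorem*}

For comparison, the conjecture with coefficients was proved by Higson and Kasparov \cite{HK01} for groups with the Haagerup property. It was proved by Lafforgue \cite{Laf12} for groups acting properly on uniformly locally finite hyperbolic graphs, which covers proper actions on buildings with $W$ hyperbolic. Our proof does not use Lafforgue's theorem and reproves this case. Recently Ma, Tiwari and Yu \cite{MTY26} obtained the conjecture \emph{without} coefficients for discrete groups acting properly and \emph{cocompactly} on proper CAT(0) spaces of finite asymptotic Assouad--Nagata dimension. None of these results applies to the non-hyperbolic buildings of Example \ref{example}.

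We do not treat affine subdiagrams. Removing our hypothesis would prove the conjecture with coefficients for $\mathrm{SL}_3(\mathbb{Q}_p)$. This is open, and strong property (T) rules out methods of the kind used here \cite{Laf10}.

The proof goes as follows.
\begin{itemize}
\item Encode the elements of $W$ in a partially commutative monoid, and sort the elements of a given length into polynomially many \emph{types}.
\item Resolve the trivial representation by a complex of functions on $X$, with a contraction whose coefficients only depend on types.
\item Equip this complex with an increasing sequence of Hilbert norms. The contraction and the changes of base chamber are bounded from a later norm to an earlier one, the latter with small exponential growth.
\item Conjugate the differential by an exponential of the distance to the base chamber. One end of this deformation computes the identity of $K_0(A\rtimes_rG)$. At the other end the contraction is bounded on a weighted $\ell^2$-space, on which $C(Y)$ acts.
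\end{itemize}
Representations of small exponential growth, norms built from sums over cones, and the deformation of the differential are due to Lafforgue \cite{Laf02,Laf10,Laf12}. The use of an amenable compact space goes back to Higson \cite{Hig00}. Two new ingredients deal with the presence of flats. The first is a weight on the cells, which we call their \emph{age}. It makes commutators with the differential decay exponentially, although geodesics do not converge. The second is a spectral radius argument (Proposition \ref{key}). It shows that one can lose an arbitrary amount in the sequence of norms at each step, so that only crude polynomial counts are needed.

Section \ref{section2} contains the combinatorics of affine-free Coxeter groups and buildings. In section \ref{section3} we build the complex and its norms, and we let crossed products act on it. In section \ref{section4} we compute the index and give the applications.

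\section{Combinatorics of affine-free buildings}\label{section2}

We refer to \cite{AB08} for Coxeter groups and buildings. Throughout the article $(W,S)$ is affine-free, with $S$ finite and nonempty, and $(X,\delta)$ is a uniformly locally finite building of type $(W,S)$. We write $l$ for the length on $W$ and $d=l\circ\delta$. We fix $q\geq2$ such that balls of radius $L$ in $X$ have at most $q^L$ chambers. Automorphisms of $X$ may induce a diagram automorphism, and we put $\widehat W=W\rtimes\Aut(W,S)$. The letter $C$ denotes constants which only depend on $(W,S)$.

A product $vu$ is \emph{reduced} if $l(vu)=l(v)+l(u)$, and $v$ is then a \emph{prefix} of $vu$. We write $\Des(w)=\{s\in S\mid l(ws)<l(w)\}$. This is a spherical subset of $S$.

\subsection{Walls and traces}
Let $\mathcal{Q}$ be the CAT(0) cube complex of Niblo and Reeves \cite{NR03}. It is locally finite, of finite dimension $D$, and $\widehat W$ acts on it. The group $W$ is identified with an orbit of vertices, on which the edge-path metric $d$ is the word metric. The hyperplanes of $\mathcal{Q}$, which we call \emph{walls}, correspond to the pairs $\pm\alpha$ of opposite roots. Two distinct walls $\pm\alpha,\pm\beta$ cross if and only if $|(\alpha,\beta)|<1$, for the usual bilinear form. As $(W,S)$ is affine-free, the action of $W$ on $\mathcal{Q}$ is cocompact, by a theorem of Caprace and M\"uhlherr \cite{CM05}.

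For vertices $a,b$, let $I(a,b)$ be the set of vertices on geodesics from $a$ to $b$. Let $N(a)$ be the set of walls separating $e$ from $a$. We order it by $H<H'$ if $H$ is disjoint from $H'$ and separates $e$ from $H'$. Two walls of $N(a)$ are incomparable exactly when they cross, so antichains have at most $D$ elements. The map $b\mapsto N(b)$ identifies $I(e,a)$ with the set of lower sets of $N(a)$. The prefixes of $w\in W$ are the elements of $W\cap I(e,w)$.

\begin{lemma}\label{round}
There is an integer $K\geq1$ such that for every vertex $a$ and every $w\in W$, the set $I(a,w)$ contains an element of $W$ at distance at most $K$ from $a$.
\end{lemma}
\begin{proof}
By cocompactness we may assume that $a$ lies in a fixed finite set. Then $N(a)$ is contained in a fixed finite set $\Sigma$ of walls. By \cite{DFHM24}, there is a finite subset of $W$ in which every $w$ has a prefix $b$ with $N(b)\cap\Sigma=N(w)\cap\Sigma$. (Take $m$ such that the walls of $\Sigma$ are $m$-small, and let $b$ be the $m$-low element in the $m$-Shi region of $w$.) We have $N(a)\cap N(w)\subset N(b)\subset N(w)$, hence $b\in I(a,w)$.
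\end{proof}

Two distinct walls are \emph{in contact} if they are dual to edges with a common vertex. The next lemma is a form of the virtual specialness theorem of Haglund and Wise \cite{HW10}.

\begin{lemma}\label{labels}
There are a finite $\widehat W$-set $\Lambda$, an invariant symmetric irreflexive relation on $\Lambda$ called \emph{independence}, and an equivariant labelling of the walls by $\Lambda$, with the following property. Two walls in contact have distinct labels, and these are independent if and only if the walls cross.
\end{lemma}
\begin{proof}
The ring $\mathcal{O}$ generated by the numbers $2\cos(\pi/m_{s,t})$ is a free abelian group of finite rank. The roots lie in $\mathcal{O}^S$, on which $2(\cdot,\cdot)$ takes values in $\mathcal{O}$. By cocompactness there are finitely many orbits of pairs $(\pm\alpha,\pm\beta)$ of walls in contact. Let $V\subset\mathcal{O}$ be the finite set of values of $4(\alpha,\beta)^2$ on these pairs. Choose $n$ such that reduction modulo $n$ is injective on $V$, and $\alpha\not\equiv\pm\beta$ for all these pairs. Label each wall by $\pm\alpha$ modulo $n$. Declare two distinct labels independent if $4(\alpha,\beta)^2$ is congruent to an element of $V\cap[0,4)$.
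\end{proof}

Let $W_0$ be the kernel of the action of $W$ on $\Lambda$. Let $\mathbb{M}$ be the monoid generated by $\Lambda$, subject to the relations that independent labels commute. Its elements are called \emph{traces}, and we recall some standard facts about them \cite{DR95}. The monoid $\mathbb{M}$ is cancellative. The \emph{heap} of $\tr=\lambda_1\cdots\lambda_n$ is the labelled poset on $\{1,\ldots,n\}$ generated by the relations $i<j$ for which $\lambda_i$ occurs before $\lambda_j$ and is not independent of it. Prefixes of $\tr$ correspond to lower sets of its heap. For lower sets $A\subset A'$ we write $\tr[A,A']$ for the trace with heap $A'\setminus A$.

The \emph{content} $\nu(A)\in\mathbb{N}^\Lambda$ counts the occurrences of each label in $A$. Since these occurrences form a chain, lower sets satisfy $A\subset A'$ if and only if $\nu(A)\leq\nu(A')$. In particular a lower set is determined by its content. We shall often use the following description.
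\begin{equation}\label{levi}
\parbox{0.85\textwidth}{The lower sets of $\tr_1\tr_2$ are the unions $A_1\cup A_2$ of lower sets of $\tr_1$ and $\tr_2$ such that the labels of $A_2$ are independent of the labels of the complement of $A_1$ in $\tr_1$.}
\end{equation}

By Lemma \ref{labels}, the edges at a vertex of $\mathcal{Q}$ have distinct labels, and two of them span a square exactly when their labels are independent. Hence following labelled edges defines a partial right action of $\mathbb{M}$ on the vertices, which commutes with $W_0$. The labels along a geodesic from $e$ to $a$ define a trace $\tr(a)$. Its heap is the poset $N(a)$. Indeed, crossing walls have independent labels. If $H'$ covers $H$ in $N(a)$, these two walls are in contact and do not cross, so their labels are not independent. It follows that
\begin{equation}\label{poly}
|I(e,a)|\leq(1+d(e,a))^{|\Lambda|}.
\end{equation}
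Writing $v\cdot\tr$ for the action of $\widehat W$ on $\mathbb{M}$, we also have
\begin{equation}\label{concat}
\tr(vu)=\tr(v)\,(v\cdot\tr(u))\qquad\text{if $vu$ is reduced.}
\end{equation}

The \emph{level} $\lev(H)$ of $H\in N(a)$ is the largest cardinality of a chain of $N(a)$ ending at $H$. It does not depend on $a$. The \emph{height} $\hgt(a)$ is the largest level in $N(a)$, with $\hgt(e)=0$. At most $D$ walls of $N(a)$ have a given level, so $\hgt(a)\geq d(e,a)/D$.

\subsection{Types and test sets}
Let $\lambda\in\Lambda$ act on $\mathbb{R}^\Lambda$ by replacing $x_\lambda$ with $1+\max_\mu x_\mu$, where $\mu$ runs over the labels which are not independent of $\lambda$. This defines a right action of $\mathbb{M}$. Each coordinate of $x\tr$ has the form $\max_\mu(x_\mu+n_\mu)$ with $n_\mu\in\{-\infty,0,\ldots,|\tr|\}$. For $x=0$ and $\tr=\tr(a)$, the coordinate of index $\lambda$ is the level of the last wall of $N(a)$ with label $\lambda$.

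Let $\kappa(\tr)$ be the triple formed by the content of $\tr$, its action on $\mathbb{R}^\Lambda$, and its partial action on the finite set of $W_0$-orbits of vertices. Then $\kappa$ is a monoid homomorphism, with polynomially many values on the traces of length at most $n$. Moreover $\kappa(\tr(a))$ determines $\hgt(a)$ and $W_0a$. In particular it determines whether $a\in W$.

We fix an integer $K_0\geq K+1$ which exceeds the lengths of all elements of the finite groups $W_J$. It will be enlarged once, in Proposition \ref{contraction}.

\begin{definition}
A lower set of a heap is \emph{extremal} if it, or its complement, has at most $K_0$ elements. Two traces are equivalent if they give the same set
\[\{(\nu(A),\nu(A'),\kappa(\tr[A,A']))\mid A\subset A'\text{ extremal lower sets of }\tr\}.\]
A \emph{type} is an equivalence class $\tau\subset\mathbb{M}$, and $|\tau|$ is the common length of its elements. The type of $w\in W$ is the type of $\tr(w)$.
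\end{definition}

\begin{lemma}\label{types}
\begin{enumerate}[label=(\roman*)]
\item The number of types of length at most $n$ is polynomially bounded in $n$, and $\widehat W$ permutes them.
\item The type of $w$ determines its class modulo $W_0$. For $l(b)\leq K_0$, it determines whether $b$ is a prefix of $w$, and whether $wb$ is a prefix of $w$.
\item If $vu$ is reduced, its type only depends on the types of $v$ and $u$.
\item If $vu$ is not reduced, then $u$ has a prefix $b$ of length at most $K+1$ such that $vb$ is not reduced. Hence whether $vu$ is reduced only depends on $v$ and the type of $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number of extremal lower sets of a trace is bounded, which gives (i). Their contents determine the prefixes and suffixes of length at most $K_0$ of the trace. Together with $\kappa(\tr(w))$ and \eqref{concat}, this gives (ii).

If a lower set $A_1\cup A_2$ as in \eqref{levi} is extremal, then so are $A_1$ and $A_2$. The condition in \eqref{levi} only involves contents, and $(\tr_1\tr_2)[A,A']=\tr_1[A_1,A_1']\,\tr_2[A_2,A_2']$. Thus the type of $\tr_1\tr_2$ only depends on the types of $\tr_1$ and $\tr_2$, and (iii) follows from \eqref{concat}.

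If $vu$ is not reduced, then $N(v^{-1})\cap N(u)$ is a nonempty lower set of $N(u)$. Take a minimal wall $H$ in it, and let $a$ be the vertex with $N(a)=\{H\}$. Lemma \ref{round} gives $b\in W\cap I(a,u)$ of length at most $K+1$. This proves (iv).
\end{proof}

For $U\subset\mathbb{M}$ and $\bb\in\mathbb{M}$, define the \emph{left quotient} $\bb^{-1}U=\{\tr\mid\bb\tr\in U\}$.

\begin{definition}
Let $\mathcal{U}_0(n)$ be the family of all left quotients of types of length at most $n$. Define inductively
\[\mathcal{U}_{m+1}(n)=\{U\cap V,\ UV\mid U,V\in\mathcal{U}_m(n)\}.\]
The members of these families are called \emph{test sets}.
\end{definition}

The families increase with $m$ and $n$. All elements of a test set have the same content.

\begin{lemma}\label{tests}
Each $\mathcal{U}_m(n)$ is stable under $\widehat W$ and under left quotients. For fixed $m$, its cardinality is polynomially bounded in $n$.
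\end{lemma}
\begin{proof}
For a type $\tau$, the set $\bb^{-1}\tau$ only depends on $\tau$ and the type of $\bb$, and it is empty if $|\bb|>|\tau|$. This gives the bound. The only other point to check is that left quotients of products stay in the family. Let $\mu$ be the content of $U$ and assume that $\bb\tr\in UV$. By \eqref{levi} we have $\bb=\bb_1\bb_2$ and $\tr=\tr_1\tr_2$, where $\bb_1\tr_1\in U$, $\bb_2\tr_2\in V$, and the labels of $\tr_1$ are independent of those of $\bb_2$. The content of $\bb_1$ is $\min(\nu(\bb),\mu)$. So $\bb_1$, $\bb_2$ and the independence condition do not depend on $\tr$. Hence $\bb^{-1}(UV)$ is empty or equal to $(\bb_1^{-1}U)(\bb_2^{-1}V)$.
\end{proof}

\subsection{Triangles in the building}
For $y,x\in X$, let $[y,x]$ be the set of chambers on minimal galleries from $y$ to $x$. The map $\delta(y,\cdot)$ is a $W$-isometric bijection from $[y,x]$ to the set of prefixes of $\delta(y,x)$. We have $y\in[o,x]$ if and only if $\delta(o,y)\delta(y,x)$ is reduced, and this product then equals $\delta(o,x)$. We write $\tr_{y,x}=\tr(\delta(y,x))$.

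Fix a chamber $o$. A step $(z,z')$ of a gallery is a \emph{fold} if $\delta(o,z)=\delta(o,z')$. The number of folds of a minimal gallery is bounded by a constant $K_f$ which only depends on $(W,S)$. To see this, consider the Hecke algebra with relations $T_s^2=1+\xi T_s$. Its structure constants lie in $\mathbb{N}[\xi]$. A minimal gallery from $y$ to $x$ with $k$ folds contributes a term $\xi^kT_{\delta(o,x)}$ to the product $T_{\delta(o,y)}T_{\delta(y,x)}$. The degrees of the structure constants are bounded, by a theorem of Chen and Hu \cite{CH25}.

The next proposition is our substitute for thin triangles.

\begin{proposition}\label{tripod}
One can choose $\mu(o,y,x)\in[o,x]\cap[y,x]$ for all $o,y,x\in X$ in such a way that
\begin{enumerate}[label=(\roman*)]
\item the number of values of $\mu(o,y,\cdot)$ is polynomially bounded in $d(o,y)$,
\item for fixed $o,y,y'$, whether $\mu(o,y,x)=y'$ only depends on the type of $\delta(y',x)$.
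\end{enumerate}
\end{proposition}
\begin{proof}
Enumerate $W$ by nondecreasing length. We walk from $y_0=y$ towards $x$. Given $y_i$, put $v=\delta(o,y_i)$ and $u=\delta(y_i,x)$. If $vu$ is reduced, we stop and set $\mu(o,y,x)=y_i$. Otherwise let $b$ be the first prefix of $u$ such that $vb$ is not reduced, and let $y_{i+1}\in[y_i,x]$ be the chamber with $\delta(y_i,y_{i+1})=b$. We have $l(b)\leq K+1$ by Lemma \ref{types}. The walk follows a minimal gallery to $x$, so it stops.

Let $\beta_i=|N(v^{-1})\cap N(u)|=\frac12(l(v)+l(u)-l(vu))$. If there is no fold between $y_i$ and $y_{i+1}$, then $(v,u)$ is replaced by $(vb,b^{-1}u)$, and $\beta_{i+1}<\beta_i$. Call a step \emph{exceptional} if it contains a fold or if $\beta_i\leq K$. There are at most $K_f+(K_f+1)K$ exceptional steps.

Consider a step which is not exceptional. Apply Lemma \ref{round} to $e$ and to the vertex $a$ with $N(a)=N(v^{-1})\cap N(u)$. As $\beta_i>K$, we get a nontrivial common prefix of $v^{-1}$ and $u$. Hence $l(b)=1$, and since there is no fold, $y_{i+1}\in[o,y_i]$. So $\mu(o,y,x)$ is reached from $y$ by a bounded number of moves. Each of them is either a jump of length at most $K+1$, or a move from a chamber $z$ to a chamber of $[o,z]$. Now (i) follows from \eqref{poly}.

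Assume that the walk for $x$ is $y_0,\ldots,y_k=y'$, and that $\delta(y',x')$ has the same type as $\delta(y',x)$. We have $y'\in[y_i,x]$ for all $i$. By Lemma \ref{types}, $y'\in[y_i,x']$, and $\delta(y_i,x')$ has the same type as $\delta(y_i,x)$. These two elements thus have the same prefixes of length at most $K+1$. As $y_{i+1}\in[y_i,y']\subset[y_i,x']$, the walk for $x'$ is also $y_0,\ldots,y_k$. This proves (ii).
\end{proof}

\begin{lemma}\label{partition}
For every integer $R\geq1$ there is a map $\psi:X\to X$ with $d(z,\psi(z))\leq CR$ for all $z$, which takes at most $(CR)^{|\Lambda|}$ values on each ball of radius $R$.
\end{lemma}
\begin{proof}
Fix $o$. We claim that $[o,z]\cap[o,z']$ contains a chamber at distance at most $(K+1)d(z,z')$ from $z$. Let $z=z_0,\ldots,z_k=z'$ be a minimal gallery and put $x_0=z$. Assume that $x_i\in[o,z]\cap[o,z_i]$ is defined. The projection $z^*$ of $o$ on the panel of $z_i$ and $z_{i+1}$ lies in $[o,z_i]\cap[o,z_{i+1}]$, and $d(z^*,z_i)\leq1$. Identify $[o,z_i]$ with a subset of $W$. The lower set $N(x_i)\cap N(z^*)$ misses at most one element of $N(x_i)$. Lemma \ref{round}, applied to this vertex and $e$, gives $x_{i+1}\in[o,x_i]\cap[o,z^*]$ with $d(x_i,x_{i+1})\leq K+1$. This proves the claim.

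Let $w=\delta(o,z)$. Remove from $N(w)$ every wall $H$ for which at most $(K+1)R$ walls of $N(w)$ are $\geq H$. This leaves a lower set $N(a)$. The removed set has no chain of more than $(K+1)R$ elements, so it has at most $D(K+1)R$ elements. Let $\psi(z)\in[o,z]$ correspond to an element of $W\cap I(a,e)$ at distance at most $K$ from $a$. Then $\psi(z)\in[o,x]$ for every $x\in[o,z]$ with $d(x,z)\leq(K+1)R$. By the claim, $d(z,z')\leq R$ implies $\psi(z)\in[o,z']$. A chamber of $[o,z']$ is determined by its content. So at most $(CR)^{|\Lambda|}$ of them are close enough to $z'$ to be of this form.
\end{proof}

\section{A resolution with small exponential growth}\label{section3}

\subsection{The complex and its contraction}
For a spherical subset $J\subset S$, let $\Ch_J(X)$ be the space of finitely supported functions $X\to\mathbb{C}$ whose sum over every $s$-panel is zero, for all $s\in J$. Put
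\[\Ch(X)=\bigoplus_J\Ch_J(X)\otimes{\textstyle\bigwedge^{|J|}}\mathbb{C}^J,\]
graded by $|J|$. We order $S$, drop the one-dimensional factors, and write $f=(f_J)$. The differential $\partial$ is the alternating sum of the inclusions $\Ch_J(X)\subset\Ch_{J\setminus\{s\}}(X)$. The augmentation is $\aug(f)=\sum_xf_\emptyset(x)$. Both commute with $\Aut(X)$. We write $\mathbf{1}_x\in\Ch_\emptyset(X)$ for the Dirac function at $x$.

Fix $o\in X$. For $x\in X$ and $w=\delta(o,x)$, let $\iota_x$ be the inverse of the restriction of $\delta(o,\cdot)$ to $[o,x]$. For $J\subset\Des(w)$, define
\[\sigma_{x,J}=\sum_{a\in W_J}(-1)^{l(a)}\mathbf{1}_{\iota_x(wa)}\in\Ch_J(X).\]
These functions form a basis of $\Ch_J(X)$. More precisely,
\begin{equation}\label{basis}
f=\sum_{x\,:\,J\subset\Des(\delta(o,x))}f(x)\,\sigma_{x,J}\qquad\text{for }f\in\Ch_J(X).
\end{equation}
Indeed, the difference of the two sides vanishes on the chambers farthest from $o$ in each $J$-residue. Any other chamber is the closest to $o$ in one of its $s$-panels with $s\in J$. So the difference vanishes everywhere, by descending induction on the distance to $o$.

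For $X=W$ we take $o=e$, and we recover the cellular chain complex of the Davis complex. If $\Xi\subset W$ is nonempty and convex, the augmented subcomplex $\Ch(\Xi)$ of functions supported in $\Xi$ is exact. To see this, assume that $e\in\Xi$ and filter the basis $(\sigma_{w,J})$ by $l(w)$. The graded piece at $w$ is the Koszul complex on $\Des(w)$, which is exact for $w\neq e$.

\begin{definition}
Let $c$ be a left coset of a finite subgroup $W_J$, with longest element $w$. A \emph{wall of $c$} is a wall separating two elements of $c$. All of these lie in $N(w)$. We set
\[\rho(c)=l(w),\qquad\age(c)=\sum_{H\text{ wall of }c}\bigl(\hgt(w)-\lev(H)\bigr).\]
\end{definition}

For $s\in S$, let $H_s$ be the wall separating $e$ from $s$.

\begin{lemma}\label{age}
Let $c'\subset c$ be two such cosets and let $s\in S$.
\begin{enumerate}[label=(\roman*)]
\item We have $|\age(sc)-\age(c)|\leq C$ and $\age(c')\leq\age(c)$.
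\item If $H_s$ is a wall of $c$ but not of $c'$, then $\age(c)-\age(c')\geq\rho(c)/D-1$. In all other cases $\rho(sc)-\rho(sc')=\rho(c)-\rho(c')$.
\item The type of $w$ determines $\rho(wW_J)$, $\age(wW_J)$, and whether $H_s$ is a wall of $wW_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Left multiplication by $s$ changes levels and heights by at most $1$. The walls of $c'$ are walls of $c$, and the longest element of $c'$ is a prefix of that of $c$. This gives (i). It also gives the first part of (ii), since $\lev(H_s)=1$. The difference $\rho(sc)-\rho(c)$ is $0$ if $H_s$ is a wall of $c$. Otherwise it is $\pm1$, according to the side of $H_s$ containing $c$. This gives the second part.

Let $w_0$ be the shortest element of $wW_J$. By Lemma \ref{types}, the type of $w$ determines $w^{-1}w_0$, hence the content of the extremal lower set $N(w_0)$, hence $\kappa(\tr(w_0))$. By \eqref{concat} it determines $\kappa(\tr(w_0a))$ for all $a\in W_J$. So it determines the labels and levels of the walls of $wW_J$, as well as the length and height of its longest element. Finally, $H_s$ is the only wall of level $1$ with its label.
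\end{proof}

\begin{proposition}\label{contraction}
There is a linear map $h$ of degree $1$ on $\Ch(W)$ such that $\partial h+h\partial=1-\mathbf{1}_e\aug$, and $h\sigma_{w,J}$ is supported on the prefixes of $w$. For a reduced product $w=vu$, put $\eta_{J',J}(v,u)=(h\sigma_{w,J})_{J'}(v)$ if $J\subset\Des(w)$, and $\eta_{J',J}(v,u)=0$ otherwise. One can choose $h$ so that
\begin{enumerate}[label=(\roman*)]
\item $|\eta_{J',J}(v,u)|\leq C$,
\item if $\eta_{J',J}(v,u)\neq0$, then $\age(vW_{J'})\leq\age(wW_J)+C$ and $\rho(vW_{J'})\leq\rho(wW_J)$,
\item if $K_0$ is large enough, $\eta_{J',J}(v,u)$ only depends on the types of $v$ and $u$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $r\geq0$, let $a_r(w)\in I(e,w)$ be the vertex given by the walls of $N(w)$ of level at most $r$. Let $p_r(w)$ be the shortest element of $W\cap I(a_r(w),w)$, where ties are broken by a fixed total order on contents. Then $d(a_r(w),p_r(w))\leq K$. Moreover $p_0(w)=e$, and $p_r(w)=w$ for $r\geq\hgt(w)$.

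Let $\mathcal{T}$ be the chain complex spanned by the tuples $(w_0,\ldots,w_k)$ of elements of $W$, modulo those with two equal consecutive entries. The prism operator
\[\Pi_r(w_0,\ldots,w_k)=\sum_{i=0}^k(-1)^i\bigl(p_r(w_0),\ldots,p_r(w_i),p_{r+1}(w_i),\ldots,p_{r+1}(w_k)\bigr)\]
is a chain homotopy from $p_r$ to $p_{r+1}$. It kills the tuples on which these two maps agree.

By induction on the degree, we construct $W$-equivariant chain maps $\Psi:\Ch(W)\to\mathcal{T}$ and $\Phi:\mathcal{T}\to\Ch(W)$, equal to the identity in degree $0$. We require that $\Psi\sigma_{w,J}$ only involves elements of $wW_J$, and that $\Phi$ sends a tuple to a chain supported in its convex hull. This is possible because the corresponding augmented subcomplexes are exact. For $\Psi$ one also averages over the finite stabilizer of each coset. We have $\Phi\Psi=1$. Indeed, by induction on $|J|\geq1$, the chain $(\Phi\Psi-1)\sigma_{w,J}$ is a cycle of top degree in $\Ch(wW_J)$, so it vanishes. Therefore
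\[h=\sum_{r\geq0}\Phi\,\Pi_r\Psi\]
satisfies $\partial h+h\partial=1-\mathbf{1}_e\aug$.

Fix $w$ and $J\subset\Des(w)$, and put $c=wW_J$. The $r$-th term of $h\sigma_{w,J}$ is supported in the convex hull $\Xi_r$ of $p_r(c)\cup p_{r+1}(c)$. This hull consists of prefixes of $w$ of height at most $r+1+K$. For $w'\in c$ we have $d(a_r(w'),a_r(w))\leq d(w',w)$, and $d(a_r(w),a_{r+1}(w))\leq D$. So the number of walls separating two points of $\Xi_r$ is bounded by a constant $K_1$, which does not depend on $K_0$. By equivariance, the value at $v$ of the $r$-th term is a function of $J$, $J'$ and the family
\begin{equation}\label{family}
\bigl(v^{-1}p_i(wa)\bigr)_{a\in W_J,\ i\in\{r,r+1\}}.
\end{equation}
It vanishes unless all members of this family have length at most $K_1$. In particular it is bounded. If it is nonzero, then $r<\hgt(w)$, so $r\leq\hgt(p_r(w))\leq r+K$ and $|r-\hgt(v)|\leq K+K_1$. This proves (i).

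If $\eta_{J',J}(v,u)\neq0$, the coset $c'=vW_{J'}$ lies in some $\Xi_r$. Hence $\rho(c')\leq\rho(c)$, and the longest element of $c'$ has height at most $\min(\hgt(w),r+1+K)$. Let $H\in N(w)$ have level at most $r$ and not be a wall of $c$. Then $H$ separates $e$ from every point of $p_r(c)\cup p_{r+1}(c)$, so it is not a wall of $c'$. Thus each wall of $c'$ is either a wall of $c$, or contributes at most $K$ to $\age(c')$. This proves (ii).

Take $K_0\geq K_1+2K+1$ and assume that the types of $v$ and $u$ are known. They determine $\Des(w)$ and the contents of the elements $wa$, $a\in W_J$. Consider the vertices $b\in I(e,w)$ with $d(b,v)\leq K_0$. In the decomposition \eqref{levi} of $N(b)$ given by \eqref{concat}, both parts are extremal. So we know the contents of these vertices and the values $\kappa(\tr(b))$. The contents give the order relation and the labelled edges between them. Following these edges from $v$, whose class modulo $W_0$ is known, we obtain the vertices $v^{-1}b$.

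Now let $d(b,v)\leq K_1+K$. We have $b=a_i(wa)$ if and only if $b\in I(e,wa)$, $\hgt(b)\leq i$, and every neighbour of $b$ in $I(b,wa)$ has height greater than $i$. This can be decided from the above data. If it holds, all the candidates for $p_i(wa)$ are within distance $K$ of $b$, so $v^{-1}p_i(wa)$ is known as well. If it holds for no such $b$, then $d(v,p_i(wa))>K_1$. Hence we know the family \eqref{family} whenever it contributes. This proves (iii).
\end{proof}

From now on $K_0$ is fixed as in (iii). We transport $h$ to the building by
\[h^o\sigma_{x,J}=(\iota_x)_*h\sigma_{\delta(o,x),J}.\]
For $x'\in[o,x]$, the map $\iota_{x'}$ is a restriction of $\iota_x$. So $(\iota_x)_*$ intertwines the differentials and the contractions on chains supported on the prefixes of $\delta(o,x)$. It follows that $\partial h^o+h^o\partial=1-\mathbf{1}_o\aug$.

Let $\rho_o$ be the operator which multiplies $f_J$ by $x\mapsto\rho(\delta(o,x)W_J)$. This function is constant on $J$-residues, so $\rho_o$ preserves $\Ch(X)$. Fix $T$ with $2^T>q$. For $0\leq t\leq T$ define
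\[\partial_t^o=2^{t\rho_o}\partial\,2^{-t\rho_o},\qquad h_t^o=2^{t\rho_o}h^o\,2^{-t\rho_o},\qquad\Theta_t^o=\mathbf{1}_o\aug2^{-t\rho_o}.\]
We have
\begin{equation}\label{homotopy}
(\partial_t^o)^2=0,\qquad\partial_t^oh_t^o+h_t^o\partial_t^o=1-\Theta_t^o.
\end{equation}

\subsection{A scale of norms}
Fix $\eps>0$, put $\gamma_0=\eps/D$, and let $\gamma\in\{0,\gamma_0\}$. If $\tau$ is the type of an element $w\in W$, Lemma \ref{age} allows us to set
\[\omega_{J,\gamma}(\tau)=2^{\eps\age(wW_J)+\gamma l(w)},\qquad n_m(\tau)=(2+|\tau|)^m.\]
For $o,y\in X$ and a test set $U$, put
\[Z_o(\tau,y,U)=\{x\in X\mid\tr_{o,x}\in\tau,\ y\in[o,x],\ \tr_{y,x}\in U\}.\]
We write $f_J(Z)=\sum_{x\in Z}f_J(x)$.

\begin{definition}
For a family $f=(f_J)$ of finitely supported functions on $X$ and $m\geq0$, define
\begin{align*}
|f|_{o,\gamma}^2&=\sum_{J,\tau}\omega_{J,\gamma}(\tau)^2\sum_{x\,:\,\tr_{o,x}\in\tau}|f_J(x)|^2,\\
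\|f\|_{o,m,\gamma}^2&=\sum_{J,\tau}\omega_{J,\gamma}(\tau)^2\,n_m(\tau)^2\sum_{y\in X}\ \sum_{U\in\mathcal{U}_m(n_m(\tau))}\bigl|f_J(Z_o(\tau,y,U))\bigr|^2.
\end{align*}
\end{definition}

These are Hilbert norms, increasing with $m$. An automorphism $g$ of $X$ carries the norms based at $o$ to those based at $go$, and $g\partial_t^og^{-1}=\partial_t^{go}$. Functions supported on different types of $\delta(o,\cdot)$ are orthogonal for all norms based at $o$.

In what follows, $C_m$ denotes constants which may depend on $X$, $\eps$ and $m$, and polynomial bounds may depend on $X$ and $m$. They never depend on $t$ or on chambers. An inequality involving $m$ and $m'$ means that for every $m$ it holds for some $m'$, with the same uniformity.

Taking for $U$ the type of the empty trace, we get $|f|_{o,\gamma}\leq\|f\|_{o,0,\gamma}$. By \eqref{poly} and Lemma \ref{tests}, a chamber $x$ occurs in a number of terms of $\|f\|_{o,m,\gamma}^2$ which is polynomially bounded in $d(o,x)$. So the Cauchy--Schwarz inequality gives
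\begin{equation}\label{ball}
\|f\|_{o,m,0}\leq C_m\,q^L\,|f|_{o,0}\qquad\text{if $f$ is supported within distance $L$ of $o$.}
\end{equation}
It will be essential that the exponential rate in \eqref{ball} does not depend on $m$.

\begin{proposition}\label{base}
For $d(o,o')\leq R$ we have
\[|f|_{o',\gamma}\leq2^{C\eps R}|f|_{o,\gamma},\qquad\|f\|_{o',m,\gamma}\leq C_m2^{C\eps R}\|f\|_{o,m',\gamma}.\]
\end{proposition}
\begin{proof}
If $\delta(o',o)=s$, then $\delta(o',x)\in\{\delta(o,x),s\delta(o,x)\}$. By Lemma \ref{age}, the weights of a chamber seen from $o$ and from $o'$ therefore differ by a factor at most $2^{C\eps R}$. This gives the first inequality.

If $f$ is supported within distance $\sqrt R$ of $o$, the triangle inequality bounds $\|f\|_{o',m,\gamma}$ by $q^{\sqrt R}2^{C\eps R}|f|_{o,\gamma}$ times a polynomial in $R$. This is enough. We may thus assume that $f$ is supported on the chambers $x$ with $d(o,x)^2\geq R$.

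Let $Z'=Z_{o'}(\tau',y,U)$ with $U\in\mathcal{U}_m(n_m(\tau'))$. For a chamber $y'$ and a type $\upsilon$, put $X(y',\upsilon)=\{x\mid\tr_{y',x}\in\upsilon\}$. By Proposition \ref{tripod}(ii), $X$ is the disjoint union of those sets $X(y',\upsilon)$ on which $\mu(o,y,\cdot)=y'$. On such a set we have $y'\in[o,x]\cap[y,x]$. By Lemma \ref{types}, the type $\tau$ of $\delta(o,x)$ and the type of $\delta(y,x)$ are constant on it. Hence the condition ``$y\in[o',x]$ and $\tr_{o',x}\in\tau'$\,'' holds everywhere or nowhere on it. With $b=\delta(y,y')$, formula \eqref{concat} shows that $Z'\cap X(y',\upsilon)$ is empty or equal to
\[Z_o(\tau,y',U'),\qquad U'=\upsilon\cap b^{-1}\cdot(\tr(b)^{-1}U).\]
So $f_J(Z')$ is a sum of terms $f_J(Z_o(\tau,y',U'))$. We only keep the nonzero ones.

For such a term we have $R\leq|\tau|^2$. Consequently $|\upsilon|$, $|\tau'|$, $d(o,y)$ and $d(o',y')$ are all at most $|\tau|+2|\tau|^2$. This has three consequences.
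\begin{itemize}
\item We have $U'\in\mathcal{U}_{m'}(n_{m'}(\tau))$ for $m'$ large enough, by Lemma \ref{tests}.
\item The number of terms in the sum for $f_J(Z')$ is polynomially bounded in $|\tau|$, by Proposition \ref{tripod}(i) and Lemma \ref{types}(i).
\item A given triple $(\tau,y',U')$ occurs for a number of triples $(\tau',y,U)$ which is polynomially bounded in $|\tau|$. Indeed $y\in[o',y']$, so \eqref{poly} and Lemma \ref{tests} apply.
\end{itemize}
Apply the Cauchy--Schwarz inequality to each $f_J(Z')$ and sum. The weights cost a factor $2^{C\eps R}$, and the polynomial factors are absorbed by $n_{m'}(\tau)$ for $m'$ large enough.
\end{proof}

\begin{proposition}\label{tame}
Let $M_t$ be one of $\partial_t^o$, $h_t^o$, $\Theta_t^o$, or one of their derivatives in $t$. Then
\[\|M_tf\|_{o,m,\gamma}\leq C_m\|f\|_{o,m',\gamma}.\]
Moreover $\partial_T^o$, $h_T^o$ and $\Theta_T^o$ are bounded for $|\cdot|_{o,0}$.
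\end{proposition}
\begin{proof}
The components of $\partial_t^o$ are multiplications by bounded functions of the type of $\delta(o,x)$, and they do not increase the weights, by Lemma \ref{age}. So $\partial_t^o$ is bounded for each norm. For $\Theta_t^o$, write
\[\aug(2^{-t\rho_o}f)=\sum_\tau2^{-t|\tau|}f_\emptyset(Z_o(\tau,o,\tau)),\]
and use that $\sum_\tau n_m(\tau)^{-2}<\infty$ for large $m$.

By \eqref{basis} we have
\begin{equation}\label{kernel}
(h_t^of)_{J'}(x')=\sum_J\ \sum_{x\,:\,x'\in[o,x]}\eta^t_{J',J}\bigl(\delta(o,x'),\delta(x',x)\bigr)f_J(x),
\end{equation}
where $\eta^t_{J',J}(v,u)=2^{t(\rho(vW_{J'})-l(vu))}\eta_{J',J}(v,u)$. By Proposition \ref{contraction}, this coefficient is bounded and only depends on the types of $v$ and $u$. Where it is nonzero, the weight of $(J',x')$ is at most $2^{C\eps}$ times that of $(J,x)$.

Let $Z'=Z_o(\tau',y,U)$ be nonempty and put $v=\delta(o,y)$. For $x'\in Z'$, the class of $b=\delta(y,x')$ modulo $W_0$ does not depend on $x'$. For a type $\upsilon$, consider the set of chambers $x$ for which some $x'\in Z'\cap[o,x]$ satisfies $\tr_{x',x}\in\upsilon$. Such an $x'$ is unique, since its content is prescribed. If this set is nonempty, we claim that it equals
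\[Z_o(\tau,y,U_\upsilon),\qquad U_\upsilon=\bigl(U\cap v^{-1}\cdot(\tr(v)^{-1}\tau')\bigr)\,(b\cdot\upsilon),\]
where $\tau$ is the type given by Lemma \ref{types}(iii). One inclusion follows from \eqref{concat}. Conversely, if $x\in Z_o(\tau,y,U_\upsilon)$, then $\tr_{o,x}$ has a prefix of type $\tau'$ which begins with $\tr(v)$. As $\tau'$ is the type of an element of $W$, this prefix leads from $e$ to an element of $W$. The corresponding chamber of $[o,x]$ is the required $x'$. Therefore
\[(h_t^of)_{J'}(Z')=\sum_{J,\upsilon}\eta^t_{J',J}(\tau',\upsilon)\,f_J(Z_o(\tau,y,U_\upsilon)).\]
Apply the Cauchy--Schwarz inequality with the summable weights $(2+|\upsilon|)^{-k}$, for $k$ large. We have $|\tau|=|\tau'|+|\upsilon|$. So if $U\in\mathcal{U}_m(n_m(\tau'))$, then $U_\upsilon\in\mathcal{U}_{m+2}(n_{m+2}(\tau))$. For the same reason, a given triple $(\tau,y,U_\upsilon)$ comes from a number of triples $(\tau',U,\upsilon)$ which is polynomially bounded in $|\tau|$. This proves the estimate for $h_t^o$. Differentiating in $t$ multiplies the coefficients of the three operators by at most $C(1+|\tau|)$, which is harmless.

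For $t=T$, the coefficient in \eqref{kernel} is bounded by a constant times $2^{-Td(x',x)}$. Since $2^T>q$, Schur's test shows that $h_T^o$ is bounded for $|\cdot|_{o,0}$. The same holds for $\Theta_T^o$.
\end{proof}

Recall from \cite{CL11} that $Y$ is the closure of the set of spherical residues of $X$, where a residue is identified with the family of its projections on all spherical residues. It is a compact metrizable $\Aut(X)$-space. A function $\varphi\in C(Y)$ acts on $\Ch(X)$ by multiplying $f_J(x)$ by the value of $\varphi$ at the $J$-residue of $x$. This is a $*$-representation for each norm $|\cdot|_{o,0}$.

For $z\in X$ and $s\in S$, let $\varphi_{z,s}$ be the indicator function of the set of points of $Y$ whose projection on the $s$-panel of $z$ is $\{z\}$. These functions generate $C(Y)$. Indeed, they determine the projections on panels. By the gate property, a chamber $z$ of a spherical residue $\mathcal{R}$ lies in a subresidue $\mathcal{R}'$ exactly when it lies in the projection of $\mathcal{R}'$ on each panel of $\mathcal{R}$ containing $z$. So projections on panels determine all projections.

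The following lemma is the reason for introducing the age.

\begin{lemma}\label{gain}
If $y,z,z'$ are at mutual distance at most $R$, then
\[\|(\partial_t^z-\partial_t^{z'})f\|_{y,m,\gamma_0}\leq C_m2^{C\eps R}\|f\|_{y,m',0}.\]
For the norm $|\cdot|_{o,0}$, the operators $\partial_t^z-\partial_t^{z'}$ and $[\partial_t^o,\varphi]$, $\varphi\in C(Y)$, are compact.
\end{lemma}
\begin{proof}
Let $J'=J\setminus\{s'\}$. Call $(x,J',J)$ \emph{critical} for $(z,s)$ if $H_s$ is a wall of $\delta(z,x)W_J$ but not of $\delta(z,x)W_{J'}$. Let $\theta^{z,s}$ be the operator obtained from $\partial_t^z$ by keeping only the critical coefficients. By Lemma \ref{age}(ii) and (iii), it is uniformly bounded from $\|\cdot\|_{z,m,0}$ to $\|\cdot\|_{z,m,\gamma_0}$, and from $|\cdot|_{z,0}$ to $|\cdot|_{z,\gamma_0}$. Since balls are finite, it is compact for $|\cdot|_{z,0}$, hence for the equivalent norm $|\cdot|_{o,0}$.

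Assume that $\delta(z',z)=s$. Then $\delta(z',x)\in\{\delta(z,x),s\delta(z,x)\}$, so $(z,s)$ and $(z',s)$ have the same critical triples. By Lemma \ref{age}(ii), the other coefficients of $\partial_t^z$ and $\partial_t^{z'}$ agree. Thus $\partial_t^z-\partial_t^{z'}=\theta^{z,s}-\theta^{z',s}$. In general, sum this identity along a minimal gallery and apply Proposition \ref{base} twice to each term. This gives the estimate and the compactness of $\partial_t^z-\partial_t^{z'}$.

Finally, $\varphi_{z,s}$ equals $1$ at the $J$-residue of $x$ exactly when $\delta(z,x)W_J$ lies on the same side of $H_s$ as $e$. Hence $[\partial_t^z,\varphi_{z,s}]=[\theta^{z,s},\varphi_{z,s}]$ is compact. So is $[\partial_t^o,\varphi_{z,s}]$, and the last assertion follows.
\end{proof}

\subsection{The action of crossed products}
Let $G$ be a second countable locally compact group acting continuously on $X$, and let $A$ be a separable $G$-C$^*$-algebra. Put
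\[B=A\rtimes_rG\ \subset\ B'=C(Y,A)\rtimes_rG.\]
We denote unitizations by a tilde. We now fix $o\in X$ and write $\partial_t,h_t,\Theta_t$ for the operators based at $o$.

Let $G_R=\{g\in G\mid d(o,go)\leq R\}$. Let $B_R\subset B$ be the closure of the set of functions in $C_c(G,A)$ supported in $G_R$. For $\alpha>0$, let $\mathcal{B}_\alpha$ be the set of elements $b\in B$ for which
\[\|b\|_\alpha=\inf\Bigl\{\sum_{R\geq0}2^{\alpha R}\|b_R\|\ \Big|\ b=\sum_{R\geq0}b_R,\ b_R\in B_R\Bigr\}\]
is finite. This is a Banach algebra in which $C_c(G,A)$ is dense. For $b\in C_c(G,A)$, the norm $\|b\|_\alpha$ decreases to $\|b\|$ as $\alpha\to0$. So $B$ is the inductive limit of the Banach algebras $\mathcal{B}_\alpha$. Define $\mathcal{B}'_\alpha\subset B'$ in the same way. By continuity of $K$-theory \cite{Bla98},
\begin{equation}\label{limit}
K_0(B)=\varinjlim_{\alpha\to0}K_0(\mathcal{B}_\alpha),\qquad K_0(B')=\varinjlim_{\alpha\to0}K_0(\mathcal{B}'_\alpha).
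\end{equation}

Every Hilbert norm on $\Ch(X)$ induces a Hilbert $\widetilde B$-module norm on the algebraic tensor product $\Ch(X)\odot\widetilde B$. The estimates of the last subsection remain true for these norms. Let $\mathcal{H}$ be the completion for $|\cdot|_{o,0}$. Let $\mathcal{E}_\gamma$ be the Fr\'echet completion for the norms $\|\cdot\|_{o,m,\gamma}$, $m\geq0$. Let $\chi_L$ be the spectral projection of $\rho_o$ for $[0,L]$. It is an orthogonal projection for each of these norms, its range is a free module of finite rank, and $\chi_L\to1$ pointwise. In particular $\mathcal{E}_{\gamma_0}\subset\mathcal{E}_0\subset\mathcal{H}$.

Let $u_g$ be the canonical unitary multipliers of $B$. The algebra $C_c(G,C(Y,A))$ acts on $\Ch(X)\odot\widetilde B$ by
\[\pi(b)=\int_Gb(g)\,(g\otimes u_g)\,dg,\]
where $C(Y)$ acts on the first factor and $A$ on the second.

\begin{proposition}\label{action}
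There is a constant $C_0$, depending only on $(W,S)$, such that the following holds for $\alpha>C_0\eps$.
\begin{enumerate}[label=(\roman*)]
\item The map $\pi$ extends to a continuous homomorphism $\mathcal{B}'_\alpha\to\mathcal{L}(\mathcal{H})$, and $[\partial_T,\pi(b)]$ is compact for all $b\in\mathcal{B}'_\alpha$.
\item For $b\in\mathcal{B}_\alpha$, the operator $\pi(b)$ is continuous on $\mathcal{E}_0$ and on $\mathcal{E}_{\gamma_0}$. The commutators $[\partial_t,\pi(b)]$, $0\leq t\leq T$, are equicontinuous from $\mathcal{E}_0$ to $\mathcal{E}_{\gamma_0}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $b\in C_c(G,A)$ be supported in $G_R$, with $R\geq1$. We first prove that
\begin{equation}\label{est}
\begin{aligned}
\|\pi(b)\xi\|_{o,m,\gamma}&\leq C_m2^{C\eps R}\|b\|\,\|\xi\|_{o,m',\gamma},\\
\|[\partial_t,\pi(b)]\xi\|_{o,m,\gamma_0}&\leq C_m2^{C\eps R}\|b\|\,\|\xi\|_{o,m',0}.
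\end{aligned}
\end{equation}
Represent $\widetilde B$ faithfully on $L^2(G,V)$, by the regular representation attached to a faithful representation $V$ of $\widetilde A$. Each norm of $\xi\in\Ch(X)\odot\widetilde B$ is the supremum of the corresponding norms of the functions $\xi\zeta:G\to\Ch(X)\odot V$, over unit vectors $\zeta\in L^2(G,V)$. Put $\xi'(g)=(g^{-1}\otimes1)(\xi\zeta)(g)$. After this substitution the square of the norm is
\[\int_G\|\xi'(g)\|_{g^{-1}o,m,\gamma}^2\,dg.\]
The operator $\partial_t$ now acts on $\xi'(g)$ by $\partial_t^{g^{-1}o}$. The operator $\pi(b)$ becomes the regular representation $\lambda(b)$, acting trivially on the factor $\Ch(X)$. Hence $\lambda(b)$ has norm at most $\|b\|$ whenever one uses the same Hilbert norm on $\Ch(X)$ for all $g$. It moves the point $g^{-1}o$ by a distance at most $R$.

Let $\psi$ be given by Lemma \ref{partition}, and let $\xi'_y$ be the restriction of $\xi'$ to $\{g\mid\psi(g^{-1}o)=y\}$. On the supports of $\xi'_y$ and $\lambda(b)\xi'_y$ we have $d(g^{-1}o,y)\leq CR$. By Proposition \ref{base}, we can pass from the norms based at $g^{-1}o$ to the norms based at $y$, apply $\lambda(b)$, and pass back, at a total cost $C_m2^{C\eps R}\|b\|$. The functions $\xi'_y$ have disjoint supports. Each $g$ lies in the support of at most $(CR)^{|\Lambda|}$ of the functions $\lambda(b)\xi'_y$. Summing over $y$ gives the first inequality of \eqref{est}.

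For the second, let $\Delta_y$ act on $\xi'(g)$ by $\partial_t^{g^{-1}o}-\partial_t^y$. The constant operator $\partial_t^y$ commutes with $\lambda(b)$. So the commutator sends $\xi'_y$ to $\Delta_y\lambda(b)\xi'_y-\lambda(b)\Delta_y\xi'_y$. We conclude in the same way, using Lemma \ref{gain}.

Now let $b\in C_c(G,C(Y,A))$ be supported in $G_R$. The substitution turns $\pi(b)$ into the regular representation induced from the action of $C(Y,A)$ on $\Ch(X)\odot V$. This action is a $*$-representation for every norm $|\cdot|_{y,0}$. So the same argument gives $\|\pi(b)\|\leq C_\eps2^{C\eps R}\|b\|$ on $\mathcal{H}$, for a constant $C_\eps$. The operator $\pi(b)$ is adjointable, since it is bounded and its matrix has finitely many nonzero entries in each row and column.

For the unweighted $\ell^2$-norm, which does not depend on a base chamber, $\pi(b)$ has norm at most $\|b\|$. Hence its matrix entries depend continuously on $b\in B'$. It follows that $\pi(\sum b_R)=\sum\pi(b_R)$ is well defined on $\mathcal{B}'_\alpha$ for $\alpha>C_0\eps$. Summing \eqref{est} over $R$ gives (ii).

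Finally, let $b\in C_c(G,A)$. The operator $\partial_Tg-g\partial_T=(\partial_T^o-\partial_T^{go})g$ has a compact first factor by Lemma \ref{gain}, and $go$ takes finitely many values on the support of $b$. So $[\partial_T,\pi(b)]$ is compact. Lemma \ref{gain} also gives compactness of $[\partial_T,\varphi]$ for $\varphi\in C(Y)$. As the products $\varphi b$ span a dense subspace of $\mathcal{B}'_\alpha$, this proves (i).
\end{proof}

\section{The Baum--Connes conjecture}\label{section4}

\subsection{The index map}
Fix $\alpha>0$ and choose $\eps>0$ with $\alpha>C_0\eps$. We extend $\pi$ to matrices over the unitizations. Let $p\in M_k(\widetilde{\mathcal{B}'_\alpha})$ be an idempotent. Put
\[E=\pi(p),\qquad\dd=E\partial_tE,\qquad\hh=Eh_tE,\qquad F_t=\dd+\hh\dd\hh,\qquad Q_t=E-F_t^2.\]
For $t=T$ these operators act on $\mathcal{H}^k$. If $p\in M_k(\widetilde{\mathcal{B}_\alpha})$, they act on $\mathcal{E}_\gamma^k$ for all $t$.

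\begin{lemma}\label{algebra}
The operator $Q_t$ is a fixed noncommutative polynomial in $E$, $\partial_t$, $h_t$, $\Theta_t$ and $[\partial_t,E]$, in which every monomial contains $\Theta_t$ or $[\partial_t,E]$.
\end{lemma}
\begin{proof}
Work modulo the ideal generated by these two elements. By \eqref{homotopy} we have $\dd^2=0$ and $\dd\hh+\hh\dd=E$. Hence $\dd\hh\dd=\dd$ and $\dd\hh^2\dd=(E-\hh\dd)\hh\dd=0$. Therefore $F_t^2=\dd\hh+\hh\dd=E$.
\end{proof}

By Proposition \ref{action}(i), $Q_T$ is compact on $\mathcal{H}^k$. So $F_T$ is a Fredholm operator from the even part of $E\mathcal{H}^k$ to its odd part. Let $\ind(p)\in K_0(\widetilde B)$ be its index.

The index does not change if $\hh$ is replaced by another odd operator $\hh'$ on $E\mathcal{H}^k$ such that $\dd\hh'+\hh'\dd-E$ is compact. Indeed, these operators form a convex set, and the computation of Lemma \ref{algebra} applies to each of them. If $u$ is invertible in $M_k(\widetilde{\mathcal{B}'_\alpha})$, then $\pi(u)$ intertwines modulo compact operators the operators $\dd$ attached to $p$ and to $upu^{-1}$. Hence $\ind(upu^{-1})=\ind(p)$. The index is additive for direct sums, so we obtain a homomorphism
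\[\ind:K_0(\widetilde{\mathcal{B}'_\alpha})\longrightarrow K_0(\widetilde B).\]

\begin{proposition}\label{key}
For every idempotent $p\in M_k(\widetilde{\mathcal{B}_\alpha})$ we have $\ind(p)=[p]$.
\end{proposition}
\begin{proof}
With respect to the decomposition into even and odd degrees, put
\[P_t=\begin{pmatrix}Q_t^2&Q_t(1+Q_t)F_t\\Q_tF_t&1-Q_t^2\end{pmatrix},\qquad P'=\begin{pmatrix}0&0\\0&1\end{pmatrix}.\]
Since $Q_t$ commutes with $F_t$ and $Q_tF_t^2=Q_t(1-Q_t)$, the operator $P_t$ is idempotent. On $\mathcal{H}^k$ the difference $P_T-P'$ is compact, and the usual formula for the connecting map gives $\ind(p)=[P_T]-[P']$.

For $t<T$ we only know that $P_t$ acts on the Fr\'echet module $\mathcal{E}_0^k$. We therefore truncate it. The operators
\[P_{t,L}=\chi_LP_t\chi_L\]
are matrices of finite size over $\widetilde B$. They depend continuously on $t$, by Proposition \ref{tame}. We claim that the spectral radius of $P_{t,L}-P_{t,L}^2$ tends to $0$ as $L\to\infty$, uniformly in $t$.

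The operators $E$, $\partial_t$, $h_t$ and $\Theta_t$ are equicontinuous on $\mathcal{E}_0^k$ and on $\mathcal{E}_{\gamma_0}^k$. The operators $\Theta_t$ and $[\partial_t,E]$ are equicontinuous from $\mathcal{E}_0^k$ to $\mathcal{E}_{\gamma_0}^k$. By Lemma \ref{algebra}, so are $Q_t$ and $P_t-P'$. The definition of the weights gives
\[\|(1-\chi_L)\xi\|_{o,m,0}\leq2^{-\gamma_0(L-C)}\|\xi\|_{o,m,\gamma_0}.\]
As $P_t$ is idempotent and $P'$ commutes with $\chi_L$, we have
\[P_{t,L}-P_{t,L}^2=\chi_LP_t(1-\chi_L)(P_t-P')\chi_L.\]
Letting the constants depend on $p$, we obtain
\[\|(P_{t,L}-P_{t,L}^2)\xi\|_{o,m,0}\leq C_m2^{-\gamma_0L}\|\xi\|_{o,m',0},\]
where $m'$ and $C_m$ do not depend on $t$ or $L$. Choose an integer $j$ with $2^{j\gamma_0}>q$. Apply the last inequality $j$ times, starting with $m=0$ and ending with some index $m_j$, and then apply \eqref{ball}. For $\xi$ in the range of $\chi_L$ we get
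\[|(P_{t,L}-P_{t,L}^2)^j\xi|_{o,0}\leq C_{m_j}2^{-j\gamma_0L}\|\xi\|_{o,m_j,0}\leq C_{m_j}'\,(2^{-j\gamma_0}q)^L\,|\xi|_{o,0}.\]
Since $j$ is fixed, this proves the claim.

Consequently, for large $L$, the spectrum of $P_{t,L}$ avoids the line $\operatorname{Re}z=1/2$ for all $t\in[0,T]$. Let $\phi$ be the indicator function of the half-plane $\operatorname{Re}z>1/2$. The class
\[x_L=[\phi(P_{t,L})]-[\chi_LP']\in K_0(\widetilde B)\]
does not depend on $t$. We compute it at both ends.

At $t=T$, the operator $P_{T,L}+(1-\chi_L)P'=P'+\chi_L(P_T-P')\chi_L$ converges to $P_T$ in norm on $\mathcal{H}^k$. So $x_L=\ind(p)$ for large $L$.

At $t=0$, the operator $E$ commutes with $\partial$, and $\aug E=p\aug$. Hence $\Gamma=E\Theta_0E=E\mathbf{1}_op\aug$ is an idempotent concentrated in degree $0$. We have
\[\dd^2=0,\qquad\dd\hh+\hh\dd=E-\Gamma,\qquad\Gamma\dd=\Gamma\hh=0.\]
As in Lemma \ref{algebra}, this gives $\dd\hh\dd=\dd$ and $\dd\hh^2\dd=0$. So $Q_0=\Gamma$ and $Q_0F_0=0$. Thus $P_0=\operatorname{diag}(\Gamma,1)$ and $x_L=[\phi(\chi_L\Gamma\chi_L)]$. Write $\chi_L\Gamma\chi_L=a_Lb_L$, with the rectangular matrices $a_L=\chi_LE\mathbf{1}_o$ and $b_L=p\aug\chi_L$. The idempotents $\phi(a_Lb_L)$ and $\phi(b_La_L)$ are equivalent. Since $\aug$ is continuous on $\mathcal{E}_0$, the matrix $b_La_L$ converges to $p\aug E\mathbf{1}_o=p$ in $M_k(\widetilde B)$. So $x_L=[p]$ for large $L$.
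\end{proof}

\begin{theorem}\label{inj}
Let $X$ be a uniformly locally finite building of affine-free type, and let $Y$ be the combinatorial compactification of its set of spherical residues. Let $G$ be a second countable locally compact group acting continuously on $X$. For every separable $G$-C$^*$-algebra $A$, the map
\[K_*(A\rtimes_rG)\longrightarrow K_*(C(Y,A)\rtimes_rG)\]
is injective.
\end{theorem}
\begin{proof}
Let $x\in K_0(B)$ have zero image in $K_0(B')$. By \eqref{limit}, for $\alpha$ small enough, $x$ comes from a class $x_\alpha\in K_0(\mathcal{B}_\alpha)$ whose image in $K_0(\mathcal{B}'_\alpha)$ is zero. By Proposition \ref{key}, the index of this image is $x$. Hence $x=0$. For $K_1$, replace $A$ by its suspension.
\end{proof}

\subsection{Applications}
We use the description of the assembly map given by Meyer and Nest \cite[Theorem 5.2]{MN06}. A separable $G$-C$^*$-algebra is \emph{weakly contractible} if it is $KK^L$-equivalent to $0$ for every compact subgroup $L$ of $G$. The group $G$ satisfies the Baum--Connes conjecture with coefficients if and only if $K_*(A\rtimes_rG)=0$ for every weakly contractible $A$.

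\begin{theorem}\label{main}
Let $X$ be a uniformly locally finite building of affine-free type. Let $G$ be a second countable locally compact group acting continuously on $X$. Then $G$ satisfies the Baum--Connes conjecture with coefficients if and only if the stabilizer $G_{\mathcal{R}}$ of every spherical residue $\mathcal{R}$ does.
\end{theorem}
\begin{proof}
The conjecture with coefficients passes to closed subgroups \cite{CE01}. Conversely, assume that it holds for the stabilizers, and let $A$ be weakly contractible.

The group $\mathcal{G}=\Aut(X)$ is second countable and locally compact, and it acts properly on $X$. By L\'ecureux's theorem \cite{Lec10}, its type-preserving subgroup acts amenably on $Y$. This subgroup is open of finite index, so $\mathcal{G}$ acts amenably as well. By Tu's theorem \cite{Tu99}, in the form \cite[Theorem 8.5]{MN06}, $C(Y)$ then lies in the localizing subcategory of $KK^{\mathcal{G}}$ generated by the algebras induced from compact subgroups.

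The separable $\mathcal{G}$-C$^*$-algebras $A_1$ with $K_*((A_1\otimes A)\rtimes_rG)=0$ form a localizing subcategory. Let $A_1$ be induced from a compact subgroup of $\mathcal{G}$. This subgroup fixes a point of the CAT(0) realization of $X$, so it stabilizes a spherical residue. Hence $A_1=\bigoplus_{\mathcal{R}}A_{\mathcal{R}}$, where $\mathcal{R}$ runs over an orbit of spherical residues and $\mathcal{G}$ permutes the summands accordingly. By Green's imprimitivity theorem, $(A_1\otimes A)\rtimes_rG$ is Morita equivalent to a direct sum of algebras $(A_{\mathcal{R}}\otimes A)\rtimes_rG_{\mathcal{R}}$. Their $K$-theory vanishes, because $A_{\mathcal{R}}\otimes A$ is weakly contractible for $G_{\mathcal{R}}$.

It follows that $K_*(C(Y,A)\rtimes_rG)=0$. By Theorem \ref{inj}, $K_*(A\rtimes_rG)=0$.
\end{proof}

\begin{corollary}
Let $X$ and $G$ be as above. If the stabilizers of the spherical residues have the Haagerup property, for example if the action is proper, then $G$ satisfies the Baum--Connes conjecture with coefficients. If moreover $G$ is discrete, then $C^*_r(G)$ satisfies the K\"unneth formula, and it has no nontrivial idempotent when $G$ is torsion-free.
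\end{corollary}
\begin{proof}
Combine Theorem \ref{main} with \cite{HK01}. The last two assertions are consequences of the conjecture, see \cite{CEO04} and \cite{BCH94}.
\end{proof}

\begin{corollary}\label{KM}
Let $\mathbf{G}$ be a minimal split Kac--Moody group over a finite field, with affine-free Weyl group. Let $X_+$ and $X_-$ be its two buildings. The Baum--Connes conjecture with coefficients holds for all subgroups of $\mathbf{G}$, for its quotient by the kernel of the action, and for all closed subgroups of $\Aut(X_\pm)$. In particular it holds for the geometric completions of $\mathbf{G}$.
\end{corollary}
\begin{proof}
The product $X_+\times X_-$ is a uniformly locally finite building of affine-free type $W\times W$. The group $\mathbf{G}$ acts on it with finite stabilizers \cite{CR09}. Closed subgroups of $\Aut(X_\pm)$ act properly on $X_\pm$.
\end{proof}

\begin{example}\label{example}
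Let $n\geq3$. Consider a generalized Cartan matrix of size $n$ with $a_{i,i+1}a_{i+1,i}=3$ for all $i<n$, and $a_{i,j}=0$ for $|i-j|\geq2$. Its Coxeter diagram is a path whose edges are all labelled $6$. So $W$ is irreducible, infinite and affine-free, and all $m_{s,t}$ are finite. Let $\mathbf{G}$ be the corresponding simply connected Kac--Moody group over a sufficiently large finite field. Then $\mathbf{G}/Z(\mathbf{G})$ is an infinite, finitely presented, simple group with property (T) \cite{CR09,DJ02}. Deleting every fourth vertex of the diagram shows that $W$ contains a product of $\lfloor(n+1)/4\rfloor$ copies of the hyperbolic triangle group of type $(2,6,6)$. Hence $X_+$ and $X_-$ contain flats of that dimension, and they are not hyperbolic for $n\geq7$. By Corollary \ref{KM}, all these groups satisfy the Baum--Connes conjecture with coefficients.
\end{example}

\begin{thebibliography}{DFHM24}

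\bibitem[AB08]{AB08}
P.~Abramenko and K.~S.~Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Mathematics, vol.~248, Springer, 2008.

\bibitem[BCH94]{BCH94}
P.~Baum, A.~Connes and N.~Higson, \emph{Classifying space for proper actions and $K$-theory of group C$^*$-algebras}, Contemp. Math. \textbf{167} (1994), 241--291.

\bibitem[Bla98]{Bla98}
B.~Blackadar, \emph{$K$-theory for Operator Algebras}, second edition, Cambridge University Press, 1998.

\bibitem[CL11]{CL11}
P.-E.~Caprace and J.~L\'ecureux, \emph{Combinatorial and group-theoretic compactifications of buildings}, Ann. Inst. Fourier \textbf{61} (2011), 619--672.

\bibitem[CM05]{CM05}
P.-E.~Caprace and B.~M\"uhlherr, \emph{Reflection triangles in Coxeter groups and biautomaticity}, J. Group Theory \textbf{8} (2005), 467--489.

\bibitem[CR09]{CR09}
P.-E.~Caprace and B.~R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. \textbf{176} (2009), 169--221.

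\bibitem[CE01]{CE01}
J.~Chabert and S.~Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. \textbf{6} (2001), 127--183.

\bibitem[CEO04]{CEO04}
J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{14} (2004), 491--528.

\bibitem[CH25]{CH25}
X.~Chen and H.~Hu, \emph{Boundedness of Lusztig's $a$-function for Coxeter groups of finite rank}, arXiv:2503.06432.

\bibitem[DR95]{DR95}
V.~Diekert and G.~Rozenberg (eds.), \emph{The Book of Traces}, World Scientific, 1995.

\bibitem[DFHM24]{DFHM24}
M.~Dyer, S.~Fishel, C.~Hohlweg and A.~Mark, \emph{Shi arrangements and low elements in Coxeter groups}, Proc. Lond. Math. Soc. \textbf{129} (2024), arXiv:2303.16569.

\bibitem[DJ02]{DJ02}
J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

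\bibitem[HW10]{HW10}
F.~Haglund and D.~T.~Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem[Hig00]{Hig00}
N.~Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. \textbf{10} (2000), 563--581.

\bibitem[HK01]{HK01}
N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

\bibitem[HLS02]{HLS02}
N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem[KS91]{KS91}
G.~Kasparov and G.~Skandalis, \emph{Groups acting on buildings, operator $K$-theory, and Novikov's conjecture}, K-Theory \textbf{4} (1991), 303--337.

\bibitem[KS03]{KS03}
G.~Kasparov and G.~Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. \textbf{158} (2003), 165--206.

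\bibitem[Laf02]{Laf02}
V.~Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. \textbf{149} (2002), 1--95.

\bibitem[Laf10]{Laf10}
V.~Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes}, in: Quanta of Maths, Clay Math. Proc. \textbf{11} (2010), 323--345.

\bibitem[Laf12]{Laf12}
V.~Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012), 1--197.

\bibitem[Lec10]{Lec10}
J.~L\'ecureux, \emph{Amenability of actions on the boundary of a building}, Int. Math. Res. Not. IMRN 2010, no.~17, 3265--3302.

\bibitem[Les26]{Les26}
T.~Lescure, \emph{Bruhat decompositions of operator algebras}, arXiv:2608.11265.

\bibitem[MTY26]{MTY26}
Q.~Ma, S.~Tiwari and G.~Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.

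\bibitem[MN06]{MN06}
R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259, arXiv:math/0312292.

\bibitem[NR03]{NR03}
G.~A.~Niblo and L.~D.~Reeves, \emph{Coxeter groups act on CAT(0) cube complexes}, J. Group Theory \textbf{6} (2003), 399--413.

\bibitem[Oyo01]{Oyo01}
H.~Oyono-Oyono, \emph{Baum--Connes conjecture and group actions on trees}, K-Theory \textbf{24} (2001), 115--134.

\bibitem[Pim86]{Pim86}
M.~V.~Pimsner, \emph{$KK$-groups of crossed products by groups acting on trees}, Invent. Math. \textbf{86} (1986), 603--634.

\bibitem[Tu99]{Tu99}
J.-L.~Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, K-Theory \textbf{17} (1999), 215--264.

\end{thebibliography}
\end{document}
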